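\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\dv}{div}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fp}{\mathfrak p}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\pfd}{\mathrm{perfd}}

\begin{document}

\title[Divisorial algebras in mixed characteristic]
{On the finite generation of divisorial algebras in mixed characteristic}
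\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all divisorial algebras over a complete normal local domain of mixed characteristic with positive perfectoid signature are finitely generated. This covers BCM-regular pairs of every dimension and every residue characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Rings are commutative throughout, and $p$ is a prime number. A \emph{divisorial algebra} over a Noetherian normal domain $R$ is an algebra
$$\bigoplus_{n\in\NN^r}R(n_1D_1+\dots+n_rD_r),$$
where $D_1,\dots,D_r$ are Weil divisors on $\Spec R$. The basic example is the anticanonical algebra $\bigoplus_{n\ge0}R(-nK_R)$.

Katzman, Lyubeznik and Zhang \cite{KLZ} proved discreteness and rationality for the $F$-jumping coefficients of a principal ideal in an excellent regular local ring of characteristic $p$. Schwede and Tucker \cite{ST} did the same for all ideals in normal $F$-finite $\QQ$-Gorenstein rings. Without the $\QQ$-Gorenstein hypothesis rationality can fail \cite{Aj}, but both properties survive if the anticanonical algebra is finitely generated \cite{CEMS}. So the theory of test ideals leads to the question of which singularities have finitely generated divisorial algebras.

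For complex klt singularities finite generation follows from \cite{BCHM, HM}, and it contains the existence of flips. For strongly $F$-regular rings it was conjectured in \cite[Conjecture 1.4]{AHP}. In mixed characteristic the singularities with trivial test ideal are the BCM-regular pairs of Ma and Schwede \cite{MS}. Here the earlier general results on finite generation come from the minimal model program, which is available for threefolds of residue characteristic $p>5$ \cite{BMP, TY} and in some cases for fourfolds \cite{HW}.

In this paper we settle the mixed characteristic question for all dimensions and all $p$. We prove that \emph{if $R$ is a complete normal local domain of mixed characteristic and $(R,\Delta)$ is BCM-regular for some $\Delta$, then every divisorial algebra over $R$ is finitely generated} (Theorem \ref{main}). In fact no boundary is needed: it is enough that the perfectoid signature of Cai, Lee, Ma, Schwede and Tucker \cite{CLMST} be positive.

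It follows that flips exist over such rings. It also follows that on a log Fano scheme over a complete discrete valuation ring with globally $F$-regular special fibre, all multisection rings are finitely generated and nef divisors are semiample. Inverting $p$, we get a new proof of the existence of klt flips over $\mathbb C$ which makes no use of the minimal model program. Finally, we show that the perfectoid signature is positive exactly when $R$ carries a boundary which remains $+$-regular under small perturbations (Theorem \ref{boundary}). This extends the characterization given for $\QQ$-Gorenstein rings in \cite{CLMST}. Our results do not cover klt singularities of mixed characteristic whose signature is zero.

The proof is a counting argument. Suppose that $f$ is a generator of large degree $q$ which some valuation distinguishes from everything of lower degree. We show that many powers of $f^{1/q}$ are then independent modulo the valuation ideals, and that each of them contributes a fixed amount to a length which is bounded in advance. This bounds $q$. The argument descends from Carvajal-Rojas' bound for the order of a torsion divisor class in terms of the $F$-signature \cite{Ca}, and from its perfectoid version in \cite{CLMST}. The new point is that the divisor class need not be torsion.

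Sections 2 and 3 carry out the count under an abstract condition (*). Sections 4 and 5 supply the lengths, using Faltings' normalized length and the almost purity theorem of Bhatt and Scholze. The idea of combining these two tools is due to \cite{CLMST}, where versions of most statements of those two sections can be found. We include proofs because we need arbitrary modules and arbitrary residue fields.

\section{Preliminaries: length functions and roots}

In this section and the next, $(R,\fm)$ is an excellent normal local domain of positive dimension. We write $R^+$ for its integral closure in an algebraic closure of $\Frac R$, and $\ell$ for the usual length. A \emph{finite extension} of $R$ is a normal ring $R'$ with $R\subset R'\subset R^+$ which is finite as an $R$-module. Its rank is denoted $[R':R]$.

\begin{defi}
Let $P$ be an $R$-algebra. A \emph{length function} on $P$ assigns a number $\lambda(N)\in[0,\infty]$ to each $P$-module $N$ killed by a power of $\fm$, vanishes on the zero module, and is additive on short exact sequences. For $\gamma\in P$ we set
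$$I(P,\gamma)=\{y\in P\mid \varphi(\gamma y)\in\fm\text{ for all }\varphi\in\Hom_R(P,R)\}.$$
\end{defi}

This is an ideal of $P$ containing $\fm P$. We will work with the following condition on $R$.

\medskip
\begin{itemize}
\item[(*)] For every nonzero $c\in R$ there are an integer $M\ge1$, an element $\gamma\in R^+$ with $\gamma^M=c$, and a real number $\delta>0$ with the following property. For every finite extension $R'$ containing $\gamma$ there is an $R'$-algebra $P$ with a length function $\lambda$ such that
$$0<\lambda(P/\fm P)<\infty\quad\text{and}\quad\lambda\big(P/I(P,\gamma)\big)\ge\delta\,\lambda(P/\fm P).$$
\end{itemize}
\medskip

Informally, a fixed proportion of the generators of $P$ span free $R$-summands, even after multiplication by $\gamma$. What matters is that $\delta$ does not depend on $R'$. Note that $\delta\le1$.

\begin{lem}\label{upper}
If $\lambda$ is a length function on $P$ and $J\subset R$ is $\fm$-primary, then $\lambda(P/JP)\le\ell(R/J)\,\lambda(P/\fm P)$.
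\end{lem}

\begin{proof}
A composition series of $R/J$ induces a filtration of $P/JP$ whose factors are quotients of $P/\fm P$.
\end{proof}

The next lemma is the only place where it matters that our algebras come from divisors.

\begin{lem}\label{roots}
Let $D$ be an effective Weil divisor, $R'$ a finite extension and $P$ an $R'$-algebra. Suppose that $z\in R'$ satisfies $z^l\in R(-lD)$ for some $l\ge1$. Then $\varphi(zP)\subset R(-D)$ for all $\varphi\in\Hom_R(P,R)$.
\end{lem}

\begin{proof}
Let $\fp$ be a height one prime of $R$, and let $b\in R$ generate $R(-D)_\fp$. Then $z/b$ is integral over $R_\fp$. Since $R'$ is normal, $tz\in bR'$ for some $t\in R\setminus\fp$, and so $t\varphi(zP)\subset bR$. Thus $\varphi(zP)\subset R(-D)_\fp$ for every such $\fp$.
\end{proof}

\section{A sufficient condition for the finite generation of divisorial algebras}

Our goal in this section is the following criterion.

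\begin{thm}\label{criterion}
If $R$ satisfies condition (*), then every divisorial algebra over $R$ is finitely generated.
\end{thm}

Replacing the divisors by linearly equivalent ones, we may assume that the algebra is
$$S=\bigoplus_{a\in\NN^r}I_aT^a\subset R[T_1,\dots,T_r],\qquad I_a=R\Big(-\sum a_iD_i\Big),$$
with all $D_i$ effective. Fix a nonzero $c\in R$ with $\dv c\ge\sum D_i$, and let $M,\gamma,\delta$ be given by (*).

By a \emph{valuation} we mean a $\ZZ$-valued valuation $v$ of $\Frac R$ which is non-negative on $R$ and positive on $\fm$. We write $v(I)$ for the least value of $v$ on an ideal $I$. Vectors are compared coordinatewise, and for $n\in\NN^r$ we put
$$\mathcal A(n)=\{a\in\NN^r\mid a\le n,\ a\ne0,\ a\ne n\}.$$

\begin{prop}\label{count}
Let $v$ be a valuation, let $0\ne n\in\NN^r$ and let $0\ne f\in I_n$. Suppose there is a linear form $\psi$ on $\mathbb R^r$ such that
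$$\psi(n)=v(f)\quad\text{and}\quad\psi(a)<v(I_a)\text{ for all }a\in\mathcal A(n).$$
Then $\max_i n_i\le M^r/\delta$.
\end{prop}

\begin{proof}
Put $q=\max_i n_i$ and choose $u\in R^+$ with $u^q=f$. Let $R'$ be a finite extension containing $u$ and $\gamma$, and let $P$ and $\lambda$ be given by (*).

\emph{Step 1: choice of exponents.} For $0\le j<q$ write
$$\frac jq\,n=a^{(j)}+t^{(j)},\qquad a^{(j)}\in\NN^r,\quad t^{(j)}\in[0,1)^r.$$
Cut $[0,1)^r$ into $M^r$ cubes of side $1/M$. There is a set $\Sigma\subset\{0,\dots,q-1\}$ with $|\Sigma|\ge q/M^r$ such that the $t^{(j)}$ with $j\in\Sigma$ lie in a single cube. We claim that
\begin{equation}\label{strict}
v\big(\varphi(\gamma u^{q-j+j'}y)\big)>v(f)+\psi(a^{(j')})-\psi(a^{(j)})
\end{equation}
for all distinct $j,j'\in\Sigma$, all $y\in P$ and all $\varphi\in\Hom_R(P,R)$.

If $j'>j$, put $k=j'-j$ and $a=a^{(j')}-a^{(j)}$. If $j'<j$, put $k=q-j+j'$ and $a=n+a^{(j')}-a^{(j)}$. In both cases $0<k<q$ and $0\le a\le n$. Moreover $a_i=k$ whenever $n_i=q$, so $a\in\mathcal A(n)$. In both cases we also have $kn/q=a+t^{(j')}-t^{(j)}$, and therefore $kn_i/q+1/M\ge a_i$ for all $i$. Hence
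$$(\gamma u^k)^{Mq}=c^qf^{kM}\in I_{Mqa}.$$
By Lemma \ref{roots}, $\varphi(\gamma u^ky)$ lies in $I_a$, so its value exceeds $\psi(a)$. For $j'<j$ this is (\ref{strict}). For $j'>j$ it gives (\ref{strict}) after multiplication by $u^q=f$.

\emph{Step 2: a list of elements.} For $x\in\NN$ let $\fa_x=\{b\in R\mid v(b)\ge x\}$ and $H(x)=\ell(R/\fa_x)$. Since $\fm^x\subset\fa_x$, the function $H$ is bounded by a polynomial. Fix $x\ge1$ and refine the chain $\fa_0\supset\fa_1\supset\dots\supset\fa_x$ to a composition series
$$R=J_1\supsetneq J_2\supsetneq\dots\supsetneq J_{H(x)+1}=\fa_x.$$
Pick $b_i\in J_i\setminus J_{i+1}$. Then $v(b_1)\le\dots\le v(b_{H(x)})<x$, and every element of $R$ of value greater than $v(b_i)$ lies in $J_{i+1}$.

Give the pair $(i,j)\in\{1,\dots,H(x)\}\times\Sigma$ the weight $v(b_i)+\psi(a^{(j)})$. Order the pairs by increasing weight, breaking ties first by increasing $i$ and then by increasing $j$. If $(i',j)$ comes after $(i,j)$, then $i'>i$.

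\emph{Step 3: independence.} Put $\fa=\fa_{x+v(f)}$. Suppose that $y\in P$ satisfies
\begin{equation}\label{relation}
y\,b_iu^j=\sum_{(i',j')>(i,j)}y_{i'j'}\,b_{i'}u^{j'}+y_0,\qquad y_{i'j'}\in P,\quad y_0\in\fa P.
\end{equation}
We claim that $y\in I(P,\gamma)$.

Multiply (\ref{relation}) by $\gamma u^{q-j}$ and apply any $\varphi\in\Hom_R(P,R)$. The left side becomes $fb_i\varphi(\gamma y)$. The terms with $j'=j$ add up to $fb$ for some $b\in J_{i+1}$. By (\ref{strict}) and the choice of the order, each term with $j'\ne j$ has value greater than
$$v(b_{i'})+v(f)+\psi(a^{(j')})-\psi(a^{(j)})\ge v(f)+v(b_i).$$
The last term lands in $\fa$, so its value also exceeds $v(f)+v(b_i)$. Dividing by $f$, we find that $b_i\varphi(\gamma y)-b$ has value greater than $v(b_i)$. Hence $b_i\varphi(\gamma y)\in J_{i+1}$. Since $b_i\notin J_{i+1}$, the element $\varphi(\gamma y)$ is not a unit, which proves the claim.

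\emph{Step 4: the count.} Adjoin the elements $b_iu^j$ to the ideal $\fa P$ one at a time, starting from the last pair. This gives a chain of ideals of $P$ with $|\Sigma|H(x)$ cyclic factors. By Step 3, each factor maps onto $P/I(P,\gamma)$. Condition (*) and Lemma \ref{upper} now give
$$|\Sigma|\,H(x)\,\delta\,\lambda(P/\fm P)\le\lambda(P/\fa P)\le H\big(x+v(f)\big)\,\lambda(P/\fm P).$$
Thus $H(x+v(f))\ge|\Sigma|\delta\,H(x)$ for all $x\ge1$. Since $H(1)=1$ and $H$ is bounded by a polynomial, we must have $|\Sigma|\delta\le1$. Therefore $q\le M^r|\Sigma|\le M^r/\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Let $\mathcal G$ be the finite set of nonzero $a\in\NN^r$ with $\max_i a_i\le M^r/\delta$. It contains the standard basis vectors. Let $S'\subset S$ be the $R$-algebra generated by the $I_aT^a$ with $a\in\mathcal G$, and write $S'=\bigoplus I'_aT^a$. We will show that $S$ is integral over $S'$.

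Fix a valuation $v$. We claim that for every $n\in\NN^r$ there are real numbers $t_a\ge0$ with
\begin{equation}\label{convex}
n=\sum_{a\in\mathcal G}t_a\,a\qquad\text{and}\qquad v(I_n)\ge\sum_{a\in\mathcal G}t_a\,v(I_a).
\end{equation}
This is clear if $n=0$ or $n\in\mathcal G$. Otherwise $\max_i n_i\ge2$, so $n$ is a non-negative combination $\sum t_aa$ of the elements of $\mathcal A(n)$. Let $\mu$ be the minimum of $\sum t_av(I_a)$ over all such combinations. By the duality theorem of linear programming, there is a linear form $\psi$ with $\psi(n)=\mu$ and $\psi(a)\le v(I_a)$ for all $a\in\mathcal A(n)$.

Suppose that some $f\in I_n$ has $v(f)<\mu$. Subtracting from $\psi$ a suitable positive multiple of the sum of the coordinates, we obtain a linear form as in Proposition \ref{count}. This contradicts $n\notin\mathcal G$. So $v(I_n)\ge\mu$, and (\ref{convex}) follows by induction on $\sum n_i$.

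In (\ref{convex}) we may take $(t_a)$ to be a vertex of the polytope of non-negative solutions of $n=\sum t_aa$. The vectors $a$ with $t_a>0$ are then linearly independent. By Cramer's rule there is an integer $l\ge1$, depending only on $\mathcal G$, such that all $lt_a$ are integers. Since $\prod I_a^{lt_a}\subset I'_{ln}$, we get $l\,v(I_n)\ge v(I'_{ln})$.

This inequality holds for every valuation $v$. By the valuative criterion \cite[Theorem 6.8.3]{SH}, $f^l$ is integral over the ideal $I'_{ln}$ for each $f\in I_n$. Hence $fT^n$ is integral over $S'$. So $S$ is contained in the normalization of $S'$, which is a finite $S'$-module because $R$ is excellent.
\end{proof}

\section{Perfectoidizations of finite extensions}

From now on, unless we say otherwise, $(R,\fm,k)$ is a complete Noetherian normal local domain of dimension $d$, with $\Frac R$ of characteristic $0$ and $k$ of characteristic $p$. The aim of this section is Proposition \ref{degree}.

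Choose a coefficient ring $C\subset R$ and a system of parameters $x_1=p,x_2,\dots,x_d$. Then $R$ is a finite extension of $A=C[[x_2,\dots,x_d]]$. Let $\fn$ be the maximal ideal of $A$. Fix in $R^+$ compatible $p$-power roots of the $x_i$, and of lifts to $C$ of a $p$-basis of $k$. Adjoining the latter roots to $C$ and completing, we obtain the ring $W$ of Witt vectors of the perfect closure $k'$ of $k$. Put
$$A_e=W[p^{1/p^e}][[x_2^{1/p^e},\dots,x_d^{1/p^e}]],$$
with maximal ideal $\fn_e$. Let $A_\infty$ be the $p$-adic completion of $\bigcup_eA_e$, and let $B$ be the $\fm$-adic completion of $R^+$. Our choices give a map of $A$-algebras $A_\infty\to B$.

The rings $A_\infty$ and $B$ are perfectoid. Perfectoid rings are reduced, and $p$-completed tensor products of perfectoid rings over a perfectoid ring are perfectoid. For these facts see \cite[Section 3]{BIM} and \cite[Section 2.1]{CS}. We also need the following theorem of Bhatt and Scholze. Part (c) is the case of the trivial group in their statement about Galois covers.

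\begin{thm}[{\cite[Theorems 7.4, 10.9 and 10.11]{BS}}]\label{purity}
Let $Q$ be a perfectoid ring, $g\in Q$, and $T$ a finite, finitely presented $Q$-algebra.
\begin{enumerate}
\item[(a)] There is a universal map $T\to T_\pfd$ to a perfectoid ring. The map $Q\to(Q/gQ)_\pfd$ is surjective; call its kernel $(g)_\pfd$.
\item[(b)] If $T[1/g]$ is \'etale over $Q[1/g]$, then for every $t\ge1$ and $\epsilon\in(g)_\pfd$, multiplication by $\epsilon$ on $T_\pfd/p^t$ factors through a finite free $Q/p^t$-module.
\item[(c)] If $Q[1/g]\to T[1/g]$ is an isomorphism, then $(g)_\pfd$ kills the kernel and the cokernel of $Q\to T_\pfd$.
\end{enumerate}
\end{thm}

For a finite extension $R'$ of $A$ we put
$$P(R')=(R'\otimes_AA_\infty)_\pfd.$$
This is functorial in $R'$, and there is a natural map $P(R')\to B$. For nonzero $g\in A$ we write $\fg$ for the ideal $(g)_\pfd$ of $A_\infty$. We say that $R'$ is \emph{\'etale outside $g$} if $R'[1/g]$ is \'etale over $A[1/g]$. Every $R'$ is \'etale outside some nonzero $g$.

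A module over an $A$-algebra will be called \emph{torsion} if each of its elements is killed by a power of $\fn$. The maps $A\to A_e\to A_{e+1}$ are faithfully flat. Hence the finitely presented torsion $A_\infty$-modules are the modules $N_e\otimes_{A_e}A_\infty$ with $N_e$ of finite length, and their finitely generated submodules are again finitely presented. The \emph{normalized length} of such a module is
$$\lambda(N_e\otimes_{A_e}A_\infty)=\ell_{A_e}(N_e)/p^{ed},$$
which is positive unless the module is zero. For a finitely generated torsion module, $\lambda$ is the infimum of the lengths of the finitely presented torsion modules which map onto it. For an arbitrary torsion module, it is the supremum of the lengths of the finitely generated submodules. The function $\lambda$ is additive on short exact sequences (\cite{Fa}, \cite[Section 14.5]{GR}; see also \cite[Section 2]{CLMST}).

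\begin{lem}\label{null}
Let $0\ne g\in A$. A torsion $A_\infty$-module killed by a power of $\fg$ has normalized length zero.
\end{lem}

\begin{proof}
By additivity it suffices to treat $A_\infty/(\fn A_\infty+\fg)$, and we may assume that $g$ is not a unit. The surjection $A_\infty\to A_\infty/\fg$ of perfectoid rings induces a surjection of tilts. The latter is not an isomorphism, because $0\ne g\in\fg$. Let $y\ne0$ be in its kernel. Then $(y^{1/q})^\sharp\in\fg$ for every power $q$ of $p$.

The tilt of $A_\infty$ is the $z_1$-adic completion of the perfection of $k'[[z_1,\dots,z_d]]$, and
$$A_\infty/\fn A_\infty=k'[z_1^{1/p^\infty},\dots,z_d^{1/p^\infty}]/(z_1,\dots,z_d).$$
In this quotient $(y^{1/q})^\sharp$ becomes $y^{1/q}$. Only finitely many monomials of $y$ have degree below any given bound, so $y$ has a least monomial $z^\alpha$ in the graded lexicographic order. For $e\gg0$ the ring
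$$k'[z_1^{1/p^e},\dots,z_d^{1/p^e}]/(z_1,\dots,z_d,y^{1/q})$$
is therefore spanned by the monomials not divisible by $z^{\alpha/q}$. Its length is at most $p^{ed}\sum\alpha_i/q$. So the module in question has normalized length at most $\sum\alpha_i/q$ for all large $q$.
\end{proof}

\begin{lem}\label{converse}
Let $R'$ be a finite extension of $A$ which is \'etale outside $g$, and let $\fq=(x_1^t,\dots,x_d^t)$. Suppose that the class of $z\in R'$ in $P(R')/\fq P(R')$ generates an $A_\infty$-module of normalized length zero. Then $g^{1/M}z\in\fq R^+$ for all $M\ge1$.
\end{lem}

\begin{proof}
Let $\epsilon\in\fg$. By Theorem \ref{purity}(b), multiplication by $\epsilon$ on $P(R')/\fq P(R')$ factors through a finite free $A_\infty/\fq A_\infty$-module. Every nonzero element of that module generates a submodule of positive length, so $z$ maps to zero in it. Hence $\fg z\subset\fq P(R')$, and so $\fg z\subset\fq B$.

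The $p$-adic completion of $B/\fg B=B\otimes_{A_\infty}A_\infty/\fg$ is perfectoid, hence reduced, and $g$ vanishes in it. Thus $g^{1/M}\in\fg B+p^tB$. It follows that $g^{1/M}z$ is zero in $B/\fq B=R^+/\fq R^+$.
\end{proof}

\begin{prop}\label{degree}
Let $R_1\subset R_2$ be finite extensions of $A$, put $P_i=P(R_i)$, and let $N$ be a torsion $P_1$-module.
\begin{enumerate}
\item[(a)] We have $\lambda(N\otimes_{P_1}P_2)=[R_2:R_1]\,\lambda(N)$.
\item[(b)] For every submodule $N'\subset N$, the kernel of $N'\otimes_{P_1}P_2\to N\otimes_{P_1}P_2$ has normalized length zero.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a finite extension $R_3\supset R_2$ whose fraction field is Galois over $\Frac A$, and put $P_3=P(R_3)$. Choose $g$ such that $R_1,R_2,R_3$ are \'etale outside $g$. We call a module almost zero if it is killed by a power of $\fg$, and we call a map an almost isomorphism if its kernel and cokernel are almost zero.

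\emph{Step 1.} For a torsion $A_\infty$-module $U$ put $\mu(U)=\lambda(U\otimes_{A_\infty}P_3)$. We show that $\mu=\kappa\lambda$ for a constant $0<\kappa<\infty$.

If $U'\subset U$ are torsion modules, the kernel of $U'\otimes P_3\to U\otimes P_3$ is killed by $\fg$. For modules killed by a power of $p$ this follows from Theorem \ref{purity}(b), and in general it follows by taking direct limits. By Lemma \ref{null}, $\mu$ is additive, and its value on a directed union is the supremum of its values on the members.

Let $\kappa=\mu(A_\infty/\fn A_\infty)\in[0,\infty]$. A finitely presented torsion module $U$ has, for large $e$, a filtration with $p^{ed}\lambda(U)$ factors $A_\infty/\fn_eA_\infty$. Hence $\mu(U)=\kappa\lambda(U)$ for nonzero $U$ of this kind.

By Lemma \ref{null} there is an $\epsilon\in\fg\setminus\fn A_\infty$. The module $U=\epsilon(A_\infty/\fn A_\infty)$ is nonzero and finitely presented, and $\mu(U)=\lambda(\epsilon(P_3/\fn P_3))$ is finite by Theorem \ref{purity}(b). So $\kappa<\infty$. If $\kappa$ were zero, Lemma \ref{converse} would give $g\in\fn^MR^+\cap A$ for all $M$. The ideal $\fn^M$ is integrally closed, so this would force $g=0$. Thus $\kappa>0$.

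The equality $\mu=\kappa\lambda$ now extends by directed unions to all submodules of finitely presented torsion modules. It extends by subtraction to finitely generated torsion modules, and by directed unions to all torsion modules.

\emph{Step 2.} For $i=1,2$ let $G_i$ be the set of $A$-algebra maps $R_i\to R_3$. The finite map $R_i\otimes_AR_3\to\prod_{G_i}R_3$ is an isomorphism after inverting $g$. Let $Q$ be the $p$-adic completion of $P_i\otimes_{A_\infty}P_3$, and put $T=Q\otimes_{R_i\otimes_AR_3}\prod_{G_i}R_3$. The universal property gives $T_\pfd=\prod_{G_i}P_3$. By Theorem \ref{purity}(c), the map $Q\to\prod_{G_i}P_3$ is an almost isomorphism.

Tensoring with the torsion module $N$, we get almost isomorphisms
\begin{align*}
N\otimes_{A_\infty}P_3&\longrightarrow\prod_{\sigma\in G_1}N\otimes_{P_1,\sigma}P_3,\\
(N\otimes_{P_1}P_2)\otimes_{A_\infty}P_3&\longrightarrow\prod_{\sigma\in G_2}N\otimes_{P_1,\sigma}P_3,
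\end{align*}
both natural in $N$. Every fibre of $G_2\to G_1$ has $[R_2:R_1]$ elements, so the second target is a sum of $[R_2:R_1]$ copies of the first. By Step 1,
$$\kappa\,\lambda(N\otimes_{P_1}P_2)=[R_2:R_1]\,\kappa\,\lambda(N),$$
which proves (a).

Let $U$ be the kernel in (b). The map $N'\otimes_{A_\infty}P_3\to N\otimes_{A_\infty}P_3$ has almost zero kernel. By the two almost isomorphisms, so does
$$(N'\otimes_{P_1}P_2)\otimes_{A_\infty}P_3\longrightarrow(N\otimes_{P_1}P_2)\otimes_{A_\infty}P_3.$$
The module $U\otimes_{A_\infty}P_3$ maps to the kernel of this last map, and it does so with almost zero kernel. So $\kappa\lambda(U)=0$, which proves (b).
\end{proof}

\section{The size of an element of a torsion module}

Let $N$ be a torsion $R$-module and let $z\in N\otimes_RR^+$. Represent $z$ by an element of $N\otimes_RR'$ for some finite extension $R'$ of $R$. Let $P(R')z$ be the submodule which it generates in $N\otimes_RP(R')$.

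\begin{defi}
The \emph{size} of $z$ is $|z|=\lambda\big(P(R')z\big)/[R':R]$.
\end{defi}

By Proposition \ref{degree} this number is finite and does not change when $R'$ is enlarged, so it depends only on $z$. In particular $|z|>0$ implies $z\ne0$. Clearly $|yz|\le|z|$ for $y\in R^+$. Multiplication by a high root changes the size very little.

\begin{lem}\label{small}
For every nonzero $c\in R$ we have $\lim_{M\to\infty}|c^{1/M}z|=|z|$.
\end{lem}

\begin{proof}
We may replace $c$ by a nonzero multiple, so we assume that $c\in\fn$. Choose $y=y_2,\dots,y_d$ in $A$ which kill $z$ and are such that $c,y$ is a system of parameters. Put $\gamma=c^{1/M}$. Let $R'$ be a finite extension which contains $\gamma$ and over which $z$ is defined, and put $P=P(R')$. Since $Pz/P\gamma z$ is a quotient of $P/(\gamma,y)P$,
$$|z|-|\gamma z|\le\lambda\big(P/(\gamma,y)P\big)/[R':R].$$

Let $U_j=(\gamma^j,y)P/(\gamma^{j+1},y)P$. Multiplication by $c$ embeds $A/(c,y)$ in $A/(c^2,y)$. By Proposition \ref{degree}(b), the resulting surjection
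$$P/(c,y)P\longrightarrow(c,y)P/(c^2,y)P$$
has a kernel of length zero. Reducing it modulo $\gamma$, we get $\lambda(U_0)=\lambda(U_M)$. For $j<M$, multiplication by $\gamma^{M-j}$ maps $U_j$ onto $U_M$. Therefore
$$M\lambda(U_0)\le\sum_{j<M}\lambda(U_j)=\lambda\big(P/(c,y)P\big)=[R':A]\,\ell\big(A/(c,y)\big).$$
Hence $|z|-|\gamma z|\le[R:A]\,\ell(A/(c,y))/M$.
\end{proof}

The size is defined in particular on $H^d_\fm(R^+)=H^d_\fm(R)\otimes_RR^+$. There its positivity can be tested with a single element.

\begin{lem}\label{test}
Let $R'$ be a finite extension of $R$ which is \'etale outside $g$, and let $\eta\in H^d_\fm(R^+)$ come from $H^d_\fm(R')$. If $g^{1/M}\eta\ne0$ for some $M$, then $|\eta|>0$.
\end{lem}

\begin{proof}
Represent $\eta$ by the class of some $z\in R'$ modulo $\fq=(x_1^t,\dots,x_d^t)$, and put $P=P(R')$. Since $A/\fq$ embeds in $H^d_\fn(A)$, Proposition \ref{degree}(b) shows that the kernel of $P/\fq P\to H^d_\fm(P)$ has length zero. If $|\eta|=0$, then $z$ generates a submodule of $P/\fq P$ of length zero. Lemma \ref{converse} then gives $g^{1/M}\eta=0$ for all $M$.
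\end{proof}

\section{Main results}

Fix an effective canonical divisor $K_R$ and put $\omega=R(K_R)$. Then $E=H^d_\fm(\omega)$ is an injective hull of $k$. Let $\zeta$ generate its socle. For any $R$-module $P$, Matlis duality gives $\Hom_R(P,R)=\Hom_R(E\otimes_RP,E)$. Consequently, for $y\in P$,
\begin{equation}\label{matlis}
\zeta\otimes y\ne0\iff\varphi(y)=1\text{ for some }\varphi\in\Hom_R(P,R).
\end{equation}

\begin{defi}
The \emph{perfectoid signature} of $R$ is the size of $\zeta\otimes1\in E\otimes_RR^+$. In other words,
$$s(R)=\lambda\big(P(R)/I(P(R),1)\big).$$
\end{defi}

For perfect $k$ this is the invariant of \cite{CLMST} attached to the parameters $x_1,\dots,x_d$.

\begin{prop}\label{star}
If $s(R)>0$, then $R$ satisfies condition (*).
\end{prop}

\begin{proof}
Put $\rho=\lambda(P(R)/\fm P(R))$, so that $0<s(R)\le\rho\le[R:A]$. Let $0\ne c\in R$. By Lemma \ref{small} there is a root $\gamma=c^{1/M}$ with $|\zeta\otimes\gamma|>0$.

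Given a finite extension $R'$ containing $\gamma$, take $P=P(R')$ with the normalized length. By (\ref{matlis}), $I(P,\gamma)$ is the annihilator of $\zeta\otimes\gamma\in E\otimes_RP$. So
$$\lambda\big(P/I(P,\gamma)\big)=[R':R]\,|\zeta\otimes\gamma|,\qquad\lambda(P/\fm P)=[R':R]\,\rho,$$
the second equality by Proposition \ref{degree}(a). Thus $\delta=|\zeta\otimes\gamma|/\rho$ works for every $R'$.
\end{proof}

By a \emph{boundary} we mean an effective $\QQ$-divisor $\Delta$ such that $K_R+\Delta$ is $\QQ$-Cartier. Write $l(K_R+\Delta)=\dv h$ with $l\ge1$ and $h\in R$. Multiplication by $h^{1/l}$ maps $\omega$ into $R^+$. Let
$$\eta_\Delta\in H^d_\fm(R^+)$$
be the image of $\zeta$ under the induced map. It is well defined up to a unit.

The pair $(R,\Delta)$ is \emph{$+$-regular} if $\eta_\Delta\ne0$. It is \emph{BCM-regular} \cite{MS} if $\eta_\Delta$ stays nonzero in $H^d_\fm(B')$ for every perfectoid big Cohen--Macaulay $R^+$-algebra $B'$. We call it \emph{strongly $+$-regular} if for each nonzero $c\in R$ there is an $M$ with $c^{1/M}\eta_\Delta\ne0$. This says that $(R,\Delta+\frac1M\dv c)$ is $+$-regular.

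A BCM-regular pair remains BCM-regular when a small multiple of $\dv c$ is added to $\Delta$ \cite[Proposition 6.10]{MS}. So BCM-regular pairs are strongly $+$-regular.

\begin{prop}\label{positive}
If $(R,\Delta)$ is strongly $+$-regular for some boundary $\Delta$, then $s(R)>0$.
\end{prop}

\begin{proof}
Let $R'$ be a finite extension containing $h^{1/l}$. Then $\eta_\Delta$ comes from $H^d_\fm(R')$, so $|\eta_\Delta|>0$ by Lemma \ref{test}. Multiplication by $h^{1/l}$ induces a $P(R')$-linear map $E\otimes_RP(R')\to H^d_\fm(P(R'))$ which sends $\zeta\otimes1$ to $\eta_\Delta$. Hence $s(R)\ge|\eta_\Delta|$.
\end{proof}

We can now put the pieces together.

\begin{thm}\label{main}
Let $R$ be an excellent normal local domain of mixed characteristic, with completion $\hat R$. Assume that $s(\hat R)>0$. This holds if $(\hat R,\Delta)$ is strongly $+$-regular for some boundary $\Delta$, and in particular if it is BCM-regular. Then for all Weil divisors $D_1,\dots,D_r$ on $\Spec R$, the $R$-algebra
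$$\bigoplus_{n\in\NN^r}R(n_1D_1+\dots+n_rD_r)$$
is finitely generated.
\end{thm}

\begin{proof}
The sufficient condition for $s(\hat R)>0$ is Proposition \ref{positive}. The ring $\hat R$ is a normal domain and flat base change preserves reflexive modules. So tensoring our algebra with $\hat R$ gives a divisorial algebra over $\hat R$. That algebra is finitely generated by Proposition \ref{star} and Theorem \ref{criterion}. Finite generation descends along the faithfully flat map $R\to\hat R$.
\end{proof}

A projective birational morphism of normal schemes is \emph{small} if its exceptional locus has codimension at least two.

\begin{cor}\label{flip}
Let $R$ be as in Theorem \ref{main}. For every Weil divisor $D$ there is a small morphism $Y\to\Spec R$ such that the strict transform of $D$ is $\QQ$-Cartier and relatively ample. In particular, the flip of every flipping contraction with base $\Spec R$ exists.
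\end{cor}

\begin{proof}
Take $Y=\Proj\bigoplus_{n\ge0}R(nD)$; see \cite[Lemma 6.2]{KM}. If $\pi:X\to\Spec R$ is a flipping contraction for a $\QQ$-divisor $K_X+\Gamma$, take for $D$ a positive integral multiple of $K_R+\pi_*\Gamma$.
\end{proof}

Many BCM-regular pairs arise by lifting from characteristic $p$. The next statement is inversion of adjunction \cite[Section 3]{MSTWW}, combined with the agreement of BCM-regularity and strong $F$-regularity in characteristic $p$ \cite[Section 6]{MS}.

\begin{thm}[\cite{MS, MSTWW}]\label{lift}
Let $\Delta$ be a boundary on $R$. Let $\varpi\in\fm$ be such that $R/\varpi R$ is an $F$-finite normal domain of characteristic $p$ and $V(\varpi)$ is not a component of $\Delta$. If $(R/\varpi R,\Delta|_{V(\varpi)})$ is strongly $F$-regular, then $(R,\Delta)$ is BCM-regular.
\end{thm}

\begin{cor}\label{fano}
Let $V$ be a complete discrete valuation ring of mixed characteristic with $F$-finite residue field. Let $X$ be a normal integral scheme, flat and projective over $V$, whose special fibre $X_0$ is normal and of positive dimension. Let $\Delta$ be an effective $\QQ$-divisor on $X$ whose support does not contain $X_0$. Assume that $-(K_X+\Delta)$ is $\QQ$-Cartier and ample, and that $(X_0,\Delta|_{X_0})$ is globally $F$-regular. Then
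$$\bigoplus_{n\in\NN^r}H^0(X,n_1D_1+\dots+n_rD_r)$$
is a finitely generated $V$-algebra for all Weil divisors $D_i$ on $X$. Moreover, every nef Cartier divisor on $X$ is semiample.
\end{cor}

\begin{proof}
Let $\varpi$ be a uniformizer of $V$. Global $F$-regularity gives $H^1(X_0,\cO_{X_0})=0$, and hence $H^1(X,\cO_X)=0$. So there is an ample Cartier multiple $L$ of $-(K_X+\Delta)$ with $H^1(X,jL)=0$ for all $j\ge0$. Put $S=\bigoplus_{j\ge0}H^0(X,jL)$, with homogeneous maximal ideal $\mathfrak M$. Then $S/\varpi S$ is the section ring of $L|_{X_0}$.

The zero set of $S_{>0}$ has codimension at least two in $\Spec S$, and its complement is a $\mathbb G_m$-bundle over $X$. So each divisor $D$ on $X$ pulls back to a divisor $D_S$, with $S(D_S)=\bigoplus_{j\in\ZZ}H^0(X,D+jL)$ when $D$ is integral. The divisor $K_S+\Delta_S$ is $\QQ$-Cartier, because $L_S$ is principal. The pair induced on $S/\varpi S$ is strongly $F$-regular by \cite[Proposition 5.3]{SS}.

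By Theorems \ref{lift} and \ref{main}, the algebra $\bigoplus_nS(\sum n_iD_{i,S})$ is finitely generated after localization at $\mathfrak M$. By the graded form of Nakayama's lemma it is finitely generated over $S$, and hence over $V$. The same is then true of its part of degree $j=0$, which is the algebra in the statement.

Now let $N$ be nef and Cartier. Choose finitely many homogeneous generators of $\bigoplus_{a,b\ge0}H^0(X,aL+bN)$, and let $x\in X$. The degrees of the generators which do not vanish at $x$ span a closed cone. This cone contains $(1,b)$ for every $b\in\NN$, since $L+bN$ is ample. So it contains $(0,1)$, and some generator of degree $(0,b)$ with $b>0$ does not vanish at $x$. Thus $N$ is semiample.
\end{proof}

Theorem \ref{main} also contains the corresponding statement in characteristic zero, which is due to \cite{BCHM, HM}. Symbolic powers need not commute with reduction modulo $p$, but they do commute with inverting $p$.

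\begin{cor}
Let $(X,\Delta)$ be a klt pair over $\mathbb C$, where $\Delta$ is an effective $\QQ$-divisor. For every Weil divisor $D$, the algebra $\bigoplus_{n\ge0}\cO_X(nD)$ is finitely generated.
\end{cor}

\begin{proof}
It suffices to treat the stalk at a closed point $x$. Indeed, the resulting small morphism over $\Spec\cO_{X,x}$ spreads out to a neighbourhood of $x$, and \cite[Lemma 6.2]{KM} applies there.

Spread $X,\Delta,D$ and $x$ out over a subring $T\subset\mathbb C$ which is smooth over $\ZZ$. After shrinking $\Spec T$, the family is flat with geometrically normal fibres and $K+\Delta$ is $\QQ$-Cartier on it. By \cite[Corollary 3.4]{Ta} we may also assume that the closed fibres are strongly $F$-regular pairs. Choose a map $T\to\overline{\mathbb F}_p$, and lift it to a map $T\to V=W(\overline{\mathbb F}_p)$ which sends a system of \'etale coordinates to algebraically independent elements. This lift is injective.

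Theorems \ref{lift} and \ref{main} apply to the local ring of $X_V$ at the closed point of the section $x$. Localizing, we get finite generation at $x$ over $\Frac V$. The formation of $\cO(nD)$ commutes with extension of the ground field. So finite generation descends to $\Frac T$ and then ascends to $\mathbb C$.
\end{proof}

The base of a klt flipping contraction over $\mathbb C$ locally carries a klt boundary, so this proves again that such flips exist.

\section{More on the perfectoid signature}

Positivity of the signature involves no $\QQ$-Gorenstein hypothesis. Here we use Theorem \ref{main} to show that it nevertheless produces a good boundary. In characteristic $p$ the boundary is the divisor of a Frobenius splitting \cite{SS}. In mixed characteristic we obtain it from generators of the anticanonical algebra.

We need Bhatt's vanishing theorem (\cite{Bh}, \cite[Corollary 3.7]{BMP}) in the following form. Let $Y$ be an integral scheme which is projective, surjective and generically finite over $\Spec R$. Let $Y^+$ be its absolute integral closure and $\cL$ a semiample line bundle on $Y$. Then
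\begin{equation}\label{bhatt}
H^i_\fm\big(R\Gamma(Y^+,\cL^{-j})\big)=0\qquad\text{for }i<d\text{ and }j\ge0.
\end{equation}
The usual hypothesis of bigness is automatic here, also for $\cO_Y$, because $Y$ is generically finite over $\Spec R$. Our use of (\ref{bhatt}) is dual to the standard Koszul complex proof of Skoda's theorem (cf.\ \cite{ST}).

\begin{thm}\label{boundary}
Let $R$ be a complete normal local domain of mixed characteristic. Then $s(R)>0$ if and only if $(R,\Delta)$ is strongly $+$-regular for some boundary $\Delta$.
\end{thm}

\begin{proof}
One direction is Proposition \ref{positive}. Assume that $s(R)>0$. By Corollary \ref{flip} there is a small morphism $\pi:Y\to\Spec R$ with $-K_Y$ relatively ample. Choose $N\ge1$ and nonzero $h_1,\dots,h_m\in R(-NK_R)\subset R$ such that $\cO_Y(-NK_Y)$ is invertible and generated by the $h_i$. Choose a nonzero $g\in A$, divisible in $R$ by $ph_1\cdots h_m$, such that $R$ is \'etale outside $g$.

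By Lemma \ref{small} there is an $M\ge m$ with $\zeta\otimes(gh_1^m)^{1/M}\ne0$ in $E\otimes_RR^+$. Put
$$y_i=h_i^{1/(NM)},\qquad\gamma=g^{1/M}y_1^{m-1}.$$
Since $\gamma$ divides $(gh_1^m)^{1/M}$ in $R^+$, (\ref{matlis}) gives a $\varphi\in\Hom_R(R^+,R)$ with $\varphi(\gamma)=1$.

The $y_i$ generate an invertible ideal sheaf $\cL$ on $Y^+$, which is already defined and globally generated on a finite cover of $Y$. Write
$$\mathcal H_j=H^d_\fm\big(R\Gamma(Y^+,\cL^{-j})\big).$$
The inclusion $\cO_Y(K_Y)\subset\cL^{-M}$ induces a map $E\to\mathcal H_M$. Let $\zeta'$ be the image of $\zeta$.

We first show that $\gamma\zeta'\ne0$. Extend $\varphi$ linearly over $\Frac R$. It then maps $\cL^{-M}$ to $\cO_Y(K_Y)$. Indeed, this can be checked at the points of codimension one of $Y$. These are height one primes $\fp$ of $R$, and over such a prime $\cL^{-M}$ is generated by a generator of $\omega_\fp$. The composite
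$$E\longrightarrow\mathcal H_M\overset{\gamma}{\longrightarrow}\mathcal H_M\overset{\varphi}{\longrightarrow}H^d_\fm\big(R\Gamma(Y,\cO_Y(K_Y))\big)$$
is the natural map. It is bijective because $\pi$ is small: we have $\pi_*\cO_Y(K_Y)=\omega$, and for $i>0$ the support of $R^i\pi_*\cO_Y(K_Y)$ has dimension at most $d-2-i$. Thus $\gamma\zeta'\ne0$.

Next, the Koszul complex of the $y_i$ is an exact sequence
$$0\to\cL^{-j}\to(\cL^{-j+1})^{\oplus m}\to\dots\to\cL^{-j+m}\to0.$$
For $j\ge m$ all of its terms satisfy (\ref{bhatt}). Hence the map
$$(y_1,\dots,y_m):\mathcal H_j\longrightarrow\mathcal H_{j-1}^{\oplus m}$$
is injective for $j\ge m$. It follows that there is a monomial $b$ of degree $M-m+1$ in the $y_i$ with $b\gamma\zeta'\ne0$ in $\mathcal H_{m-1}$.

Put $b'=by_1^{m-1}$, a monomial of degree $M$. The element $b\gamma\zeta'$ is the image of $g^{1/M}b'\zeta'\in\mathcal H_0$ under the map induced by the inclusion $\cO_{Y^+}\subset\cL^{-m+1}$. So $g^{1/M}b'\zeta'\ne0$.

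Now $h=(b')^{NM}$ is a monomial of degree $M$ in the $h_i$, so it lies in $R(-NMK_R)$. Therefore
$$\Delta=\frac1{NM}\dv h-K_R$$
is a boundary. The natural map $H^d_\fm(R^+)\to\mathcal H_0$ sends $\eta_\Delta$ to $b'\zeta'$, and so $g^{1/M}\eta_\Delta\ne0$. Since $p$ and $h$ are units in $R[1/g]$, the normalization of $R[b']$ is \'etale outside $g$. Lemma \ref{test} gives $|\eta_\Delta|>0$. By Lemma \ref{small}, for every nonzero $c\in R$ we have $c^{1/M'}\eta_\Delta\ne0$ for large $M'$. So $(R,\Delta)$ is strongly $+$-regular.
\end{proof}

Since $+$-regular pairs are klt \cite[Proposition 6.10]{BMP}, we obtain the following.

\begin{cor}
Whether $s(R)$ is positive does not depend on the coefficient ring, the parameters or the roots chosen in Section 4. If it is positive, then $(R,\Delta)$ is klt for some boundary $\Delta$.
\end{cor}

\end{document}
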